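# The Erdős–Hajnal conjecture for caterpillars and chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Erdős–Hajnal conjecture for every caterpillar, for every chain, and for a family that combines the two constructions. This extends the theorem of Huang, Ju and Zhou on the E-graph and the Bird, the recent theorem on paths, and Nguyen's common generalisation of these results. We also show that, for an arbitrary forest, the conjecture is equivalent to the existence of approximately homogeneous blockades of polynomial size.

## 1. Introduction

Graphs are finite, simple and non-null. A *copy* of $H$ in $G$ is an embedding of $H$ as an induced subgraph, and $G$ is *$H$-free* if there is none. A graph $H$ has the *Erdős–Hajnal (EH) property* if there is $c>0$ such that every $H$-free graph $G$ has a clique or stable set of size at least $|G|^c$. Erdős and Hajnal [7] conjectured that every graph has this property.

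### Previous results

The property is preserved by complementation and by substitution [1]. It holds for all graphs with at most five vertices [4, 6, 14]. Nguyen, Scott and Seymour [13] proved it for an infinite family of prime graphs, each having both a leaf and a vertex with exactly one non-neighbour. Huang, Ju and Zhou [9] proved it for two six-vertex graphs, the E-graph and the Bird. Tran and T. M. Nguyen [16] added another six-vertex graph.

The conjecture was then proved for all paths, independently by T. H. Nguyen [12] and by Huang, Zhou and Zhou [10]. A further independent proof, by a Google team, is reported in [12].

The strongest extension of [9] that we know is also in [12]. Let $S_{a,b,c}$ be the subdivided claw with legs of lengths $a,b,c$. Obtain $S'_{1,2,t}$ from $S_{1,2,t}$ by joining the neighbours of the centre on the first two legs. Nguyen proved that $S_{1,2,t}$ and $S'_{1,2,t}$ have the EH property for all $t$. The case $t=2$ gives the E-graph and the Bird.

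For general caterpillars and forests, polynomial bounds were known when the complement is excluded as well [11, 5].

### New results

A *caterpillar* is a tree obtained from a path by attaching any number of leaves to its vertices. A *chain*, in the sense of [3], is a graph with an ordering $v_0,\dots,v_m$ of its vertices such that, for each $i\ge1$, the vertex $v_{i-1}$ is the unique neighbour or the unique non-neighbour of $v_i$ among $v_0,\dots,v_{i-1}$.

**Theorem 1.1.** *Every caterpillar and every chain has the Erdős–Hajnal property.*

To our knowledge, the only prime trees previously known to have the property were paths and the trees $S_{1,2,t}$, so at most two of each order. Theorem 1.1 gives exponentially many, with arbitrarily many branch vertices. The smallest new trees are $S_{1,3,3}$ and the four-vertex path with a leaf attached to every vertex.

We prove a more general statement. A *rooted graph* is a graph with one distinguished vertex. Each of the following operations adds one vertex $x$ to a rooted graph with root $r$.

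| Operation | Neighbours of $x$ | New root |
|---|---|---|
| $\mathsf L$ | only $r$ | $x$ |
| $\mathsf P$ | only $r$ | $r$ |
| $\bar{\mathsf L}$ | all old vertices except $r$ | $x$ |
| $\bar{\mathsf P}$ | all old vertices except $r$ | $r$ |

For a rooted graph $J$ and a word $w$ in these letters, $Jw$ is the result of applying the letters from left to right. Put $\Gamma(w)=K_1w$.

A *run* of $w$ is a maximal interval of unbarred letters or of barred letters. A run is *closed* if it contains neither $\mathsf P$ nor $\bar{\mathsf P}$, or if it ends in $\mathsf{LL}$ or $\bar{\mathsf L}\bar{\mathsf L}$. A word is *admissible* if every run except possibly the last is closed.

**Theorem 1.2.** *For every admissible word $w$, the graph $\Gamma(w)$ has the Erdős–Hajnal property.*

Words in $\mathsf L,\mathsf P$ give all caterpillars, and words in $\mathsf L,\bar{\mathsf L}$ give all chains. These words are admissible, so Theorem 1.2 implies Theorem 1.1. Moreover,
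$$S_{1,2,t}=\Gamma(\bar{\mathsf L}\mathsf L\bar{\mathsf L}\mathsf L^t),\qquad S'_{1,2,t}=\Gamma(\mathsf L\mathsf L\bar{\mathsf L}\mathsf L^t).$$
Thus the main theorems of [9, 10, 12] are special cases. We do not use them.

Our last result concerns all forests. A *blockade* is a sequence of disjoint nonempty vertex sets, called *blocks*. Its *length* is the number of blocks, and its *width* is the smallest size of a block. An *$\varepsilon$-blockade* is a blockade of length at least $1/\varepsilon$ in which the edge density between any two blocks is at most $\varepsilon$ or at least $1-\varepsilon$.

Say that $H$ has the *blockade property* if there is $d$ such that, for every $\varepsilon\in(0,\frac12]$, every $H$-free graph with $n\ge\varepsilon^{-d}$ vertices has an $\varepsilon$-blockade of width at least $\varepsilon^dn$. This is an edge-density version of "purity" in [12], and is closely related to "niceness" in [14].

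**Theorem 1.3.** *A forest has the Erdős–Hajnal property if and only if it has the blockade property.*

The conjecture for all forests remains open. The smallest tree we do not cover is $S_{2,2,2}$.

### Method

We follow the two-stage plan of [14, 9, 10, 12]: first find approximately homogeneous blockades, then apply the iterative sparsification of [13].

Section 3 carries out the first stage. Like [12], it uses a blockade form of the Gyárfás path argument [8]. The main new ingredient is Lemma 3.5, which attaches leaves along the way.

Section 4 carries out the second stage by an induction on trees with marked edges. Using a leaf to make sparse pairs anticomplete comes from [13, 12]. Comparing the pattern of a blockade with the graph on selected non-neighbours of one vertex appears in [9, 10].

## 2. Preliminaries

Two disjoint sets are *complete* if all edges between them are present, and *anticomplete* if none is. A vertex outside $X$ is *mixed* on $X$ if it has both a neighbour and a non-neighbour in $X$. A set $S$ is *$y$-restricted* if $G[S]$ or its complement has maximum degree at most $y|S|$.

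We use three known theorems.

**Theorem 2.1** (Alon, Pach and Solymosi [1]). *If $H_1$ and $H_2$ have the EH property, so does the graph obtained by substituting $H_2$ for a vertex of $H_1$.*

**Theorem 2.2** (Rödl [15]). *For every $H$ and $y\in(0,\frac12)$ there is $\delta>0$ such that every $H$-free graph $G$ has a $y$-restricted set of size at least $\delta|G|$.*

**Theorem 2.3** (Bucić, Fox and Pham [2]). *If $K$ has the EH property, there is $a\ge1$ with the following property. For every $y\in(0,\frac12)$, every graph $G$ has a $y$-restricted set of size at least $y^a|G|$, or has at least $(y^a|G|)^{|K|}$ copies of $K$.*

We also need two elementary facts.

**Lemma 2.4.**

1. *If $\varepsilon\le\frac12$ and $S$ is $\varepsilon^4$-restricted with $|S|\ge\varepsilon^{-2}$, then $S$ contains an $\varepsilon$-blockade of width at least $\varepsilon^3|S|$.*
2. *If $G[S]$ or its complement has at most $y|S|^2/8$ edges, then $S$ has a $y$-restricted subset of size at least $|S|/2$.*

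*Proof.* For (1), put $k=\lceil1/\varepsilon\rceil$ and take $k$ disjoint subsets of size $\lfloor |S|/k\rfloor\ge\varepsilon|S|/4\ge\varepsilon^3|S|$. For (2), at least half the vertices have degree at most $y|S|/2$ in the graph with few edges. Keep those vertices. ∎

## 3. Finding blockades

**Proposition 3.1.** *Let $w$ be a word all of whose runs are closed. Suppose that $\Gamma(w')$ has the EH property for every proper prefix $w'$ of $w$. Then $H=\Gamma(w)$ has the blockade property.*

Throughout this section, $H$ is fixed and $G$ ranges over $H$-free graphs.

Let $A,B\subseteq V(G)$ be disjoint and nonempty. A *rooted copy* of $J$ in $(A,B)$ is a copy with its root in $A$ and all its other vertices in $B$. For a set $\mathcal F$ of rooted graphs, $(A,B)$ is *$\mathcal F$-free* if it has no rooted copy of a member of $\mathcal F$.

A vertex *distinguishes* $x$ and $x'$ if it is adjacent to exactly one of them. A set $X\subseteq B$ is an *$\varepsilon$-cluster for $A$* if any two vertices of $X$ are distinguished by at most $\varepsilon|A|$ vertices of $A$.

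Call $\mathcal F$ *tame* if there is $d$ such that, for every $\varepsilon\in(0,\frac12]$ and every $\mathcal F$-free pair $(A,B)$, the set $B$ contains either

- an $\varepsilon$-cluster for $A$ of size at least $\varepsilon^d|B|$, or
- an $\varepsilon$-blockade of width at least $\varepsilon^d|B|$.

It suffices to check this for sufficiently small $\varepsilon$, since we may replace $\varepsilon$ by a fixed power of itself. Since singletons are clusters, we may also assume that $|B|$ exceeds any fixed power of $1/\varepsilon$.

**Lemma 3.2.** *If $\mathcal F$ is tame, there is $d'$ with the following property. Let $\varepsilon\in(0,\frac12]$ and $k=\lceil1/\varepsilon\rceil$. Let $(B_1,\dots,B_k)$ be a blockade of width $m$ such that $(B_j,B_i)$ is $\mathcal F$-free for all distinct $i,j$. Then its union contains an $\varepsilon$-blockade of width at least $\varepsilon^{d'}m$.*

*Proof.* Shrink all blocks to size $m$. Let $d$ witness tameness, put $\delta=\varepsilon^9$, and let $A_i=\bigcup_{j\ne i}B_j$. The pair $(A_i,B_i)$ is $\mathcal F$-free, because a rooted copy uses only one vertex of $A_i$.

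Apply tameness with parameter $\delta$ repeatedly, removing a cluster from $B_i$ each time, until less than half of $B_i$ remains. If the blockade outcome ever occurs, we are done. Otherwise each $B_i$ has a subset $B_i'$ of size at least $m/2$ that is partitioned into $\delta$-clusters for $A_i$, each of size at least $\delta^dm/2$.

Independently for each $i$, choose one of these clusters $X_i$, with probability proportional to its size. For $i\ne j$, let $q_{ij}$ be the proportion of triples $(x,x',u)\in X_i\times X_i\times X_j$ in which $u$ distinguishes $x$ and $x'$.

Any two vertices of $X_i$ are distinguished by at most $\delta km$ vertices of $A_i$. A uniform vertex of the random set $X_j$ is uniform in $B_j'$ and independent of $X_i$. Hence $\mathbb E q_{ij}\le2k\delta$, and we can fix a choice with
$$\sum_{i\ne j}q_{ij}\le2k^3\delta\le16\varepsilon^6\le\varepsilon.$$

Let $p$ be the density between $X_i$ and $X_j$. Two independent uniform pairs $(x,u),(x',u')\in X_i\times X_j$ differ in adjacency with probability $2p(1-p)$. When they differ, either $u$ distinguishes $x,x'$, or $x'$ distinguishes $u,u'$. Therefore
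$$\min(p,1-p)\le2p(1-p)\le q_{ij}+q_{ji}\le\varepsilon.$$
So $(X_1,\dots,X_k)$ is an $\varepsilon$-blockade, and $d'=9d+1$ suffices. ∎

**Lemma 3.3.** *Let $\varepsilon>0$ be sufficiently small, and let $A,B$ be disjoint and nonempty. Then $B$ contains either*

- *an $\varepsilon$-cluster for $A$ of size at least $\varepsilon^7|B|$, or*
- *a blockade $(B_i)$ of length at least $1/\varepsilon$ and width at least $\varepsilon^{11}|B|$ such that, for every ordered pair of distinct indices $i,j$, some vertex of $A$ is complete to $B_i$ and anticomplete to $B_j$.*

*Proof.* Put $n=|B|$ and $t=\lceil\varepsilon^{-2}\rceil$, and suppose the first outcome fails. For each $x\in B$, the vertices of $B$ distinguished from $x$ by at most $\varepsilon|A|/2$ vertices of $A$ form an $\varepsilon$-cluster. So there are fewer than $\varepsilon^7n$ of them.

Choose $u_1,\dots,u_t\in A$ independently and uniformly. The expected number of ordered pairs in $B^2$ distinguished by no $u_i$ is at most
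$$\bigl(\varepsilon^7+(1-\varepsilon/2)^t\bigr)n^2\le\varepsilon^6n^2/2.$$
Fix a sequence for which this bound holds.

For $0\le s\le t$, partition $B$ into *$s$-cells* according to adjacency to $u_1,\dots,u_s$. Each $s$-cell has an adjacency vector in $\{0,1\}^s$; its *weight* is the number of ones in this vector. Call a cell *big* if it has more than $\varepsilon^6n$ vertices. By the choice of the sequence, big $t$-cells cover at most $n/2$ vertices.

For $s\ge1$, call an $s$-cell *terminal* if it is not big but lies in a big $(s-1)$-cell. The $0$-cell is big, so terminal cells cover at least $n/2$ vertices. For each $s$ there are at most $2\varepsilon^{-6}$ terminal $s$-cells.

There are at most $t(t+1)\le2\varepsilon^{-4}$ choices of $s\ge 1$ and a weight. Hence, for some $s$, the terminal $s$-cells of one weight cover at least $\varepsilon^4n/4$ vertices. Discard those of size less than $\varepsilon^{11}n$. This loses at most $2\varepsilon^5n\le\varepsilon^4n/8$ vertices. No remaining cell is big, so at least $\varepsilon^{-2}/8\ge1/\varepsilon$ cells remain.

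Two distinct binary vectors of equal length and weight have a coordinate with entries $(1,0)$ and a coordinate with entries $(0,1)$. So the remaining cells form the required blockade. ∎

The next two lemmas produce new tame sets from old ones.

**Lemma 3.4.** *Let $\mathcal F$ be tame. Suppose that, for every $J\in\mathcal F\setminus\{H\}$, the set $\mathcal F'$ contains $J\mathsf L$ or $J\bar{\mathsf L}$. Then $\mathcal F'$ is tame.*

*Proof.* Let $(A,B)$ be $\mathcal F'$-free and apply Lemma 3.3. We may assume that it gives a blockade $(B_i)$.

Suppose that $(B_j,B_i)$ has a rooted copy of some $J\in\mathcal F$. Then $J\ne H$, as $G$ is $H$-free. A vertex of $A$ complete to $B_j$ and anticomplete to $B_i$ extends this copy to a rooted copy of $J\mathsf L$ in $(A,B)$. A vertex of $A$ complete to $B_i$ and anticomplete to $B_j$ extends it to a rooted copy of $J\bar{\mathsf L}$. One of these is forbidden.

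Thus every pair $(B_j,B_i)$ is $\mathcal F$-free. Apply Lemma 3.2 to $\lceil1/\varepsilon\rceil$ of the blocks. ∎

**Lemma 3.5.** *Let $\mathcal F$ be tame, and suppose that:*

- *for every $J\in\mathcal F$, the set $\mathcal F'$ contains $J$ or $J\mathsf P$;*
- *for some rooted graph $K$, the set $\mathcal F'$ contains both $K\mathsf L$ and $K\mathsf{LL}$, and $K\mathsf L$ has the EH property.*

*Then $\mathcal F'$ is tame. The same holds with $\bar{\mathsf L},\bar{\mathsf P}$ in place of $\mathsf L,\mathsf P$.*

*Proof.* Put $m=|K|$. Let $d$ witness the tameness of $\mathcal F$, and let $a$ be given by Theorem 2.3 for $K\mathsf L$. Let $(A,B)$ be $\mathcal F'$-free. We may assume that $\varepsilon\le1/m$ and $|B|\ge\varepsilon^{-4a-2}$.

If $B$ has an $\varepsilon^4$-restricted subset of size at least $\varepsilon^{4a}|B|$, then Lemma 2.4(1) gives the required blockade. Otherwise $G[B]$ has at least $(\varepsilon^{4a}|B|)^{m+1}$ copies of $K\mathsf L$. So there are a copy of $K$ in $B$ and a set $X\subseteq B$, with
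$$|X|\ge\varepsilon^{4a(m+1)}|B|,$$
such that every vertex of $X$ extends this copy to a copy of $K\mathsf L$. Let $q$ be the root of the copy of $K$, and let $S$ be the set of its other vertices. Then $X$ is complete to $q$ and anticomplete to $S$.

We claim that every $u\in A$ with a neighbour $x\in X$ has a neighbour in $S$. Suppose not. If $u$ is adjacent to $q$, then $S\cup\{q,u\}$ gives a rooted copy of $K\mathsf L$ in $(A,B)$. If $u$ is not adjacent to $q$, then $S\cup\{q,x,u\}$ gives a rooted copy of $K\mathsf{LL}$. Both are forbidden, which proves the claim.

For $s\in S$, let $A_s$ be the set of neighbours of $s$ in $A$. If $A_s$ is nonempty, then $(A_s,X)$ is $\mathcal F$-free. Indeed, a rooted copy of $J$ in $(A_s,X)$ is also one in $(A,B)$, and adding $s$ gives a rooted copy of $J\mathsf P$ in $(A,B)$.

Apply tameness with parameter $\varepsilon^2$ to the nonempty sets $A_s$ in turn, starting with $X$ and passing each time to the cluster obtained. If the blockade outcome occurs, we are done. Otherwise we obtain $X'\subseteq X$, of size at least $\varepsilon^{2dm}|X|$, that is an $\varepsilon^2$-cluster for every nonempty $A_s$. By the claim, vertices of $A\setminus\bigcup_sA_s$ are anticomplete to $X'$. So any two vertices of $X'$ are distinguished by at most $m\varepsilon^2|A|\le\varepsilon|A|$ vertices of $A$, as required.

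For the barred version, interchange adjacency and non-adjacency in this argument. ∎

*Proof of Proposition 3.1.* Write $w=o_1\cdots o_m$ and $H_l=\Gamma(o_1\cdots o_l)$, so that $H_0=K_1$ and $H_m=H$. Call an index $l$ *moving* if $l=m$ or $o_{l+1}\in\{\mathsf L,\bar{\mathsf L}\}$. For $0\le i\le j\le m$, put
$$\mathcal F(i,j)=\{H_l:\ i\le l\le m,\text{ and either }l\ge j\text{ or }l\text{ is moving}\}.$$
The set $\mathcal F(0,0)$ is vacuously tame, since it contains $K_1$. We prove two implications.

*If $j<m$ and $\mathcal F(i,j)$ is tame, then $\mathcal F(i,j+1)$ is tame.* The two sets are equal if $j$ is moving. Suppose that $o_{j+1}=\mathsf P$; the barred case is the same. The only graph removed is $H_j$, and $H_j\mathsf P=H_{j+1}$ remains. The run containing $o_{j+1}$ is closed, so $o_{l+1}=o_{l+2}=\mathsf L$ for some $l\ge j+1$. Both $H_l\mathsf L$ and $H_l\mathsf{LL}$ belong to $\mathcal F(i,j+1)$. The first comes from a proper prefix, so it has the EH property. Hence Lemma 3.5 applies.

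*If $i<m$ and $\mathcal F(i,m)$ is tame, then $\mathcal F(i+1,i+1)$ is tame.* This follows from Lemma 3.4, since every member of $\mathcal F(i,m)$ has a moving index.

Together these show that $\mathcal F(m,m)=\{H\}$ is tame. Now let $G$ be $H$-free with $n\ge\varepsilon^{-2}$ vertices. Take any $\lceil1/\varepsilon\rceil$ disjoint sets of size at least $\varepsilon^3n$. Every pair of them is $\{H\}$-free, so Lemma 3.2 gives the required blockade. ∎

## 4. From blockades to cliques and stable sets

**Proposition 4.1.** *Let $H$ have the blockade property, and let $v$ be a leaf of $H$ such that $H-v$ has the EH property. Suppose that either*

1. *$H$ is a forest, or*
2. *$H=J\bar{\mathsf L}w$, where $J$ is a rooted graph with the EH property and $w$ is a word in $\mathsf L,\mathsf P$.*

*Then $H$ has the EH property.*

Fix such $H$, $v$ and $J$ for this section, taking $J=K_1$ in case (1). Put $h=|H|$, and let $H^-$ be $H-v$ rooted at the neighbour of $v$.

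### 4.1 Marked graphs

A *marked graph* is a pair $(G,D)$, where $D$ is a spanning subgraph of $G$. The edges of $D$ are *marked*. A copy of one marked graph in another is a copy of the underlying graph that sends marked edges to marked edges. Unmarked edges may be sent to edges of either kind. Define
$$\kappa(G,D)=\omega(G)\,\alpha(D),$$
where $\omega$ and $\alpha$ are the clique and stability numbers. Since $\alpha(D)\ge\alpha(G)$, we have $\kappa(G,D)\ge2$ whenever $|G|\ge2$.

Call a marked graph $M$ *good* if there is $c>0$ such that $\kappa(G,D)\ge|G|^c$ whenever $G$ is $H$-free and $(G,D)$ has no copy of $M$. A single marked edge is good.

The next lemma is the counting argument of [1], applied to marked graphs.

**Lemma 4.2.** *Let $M$ be good and let $p\in V(M)$. Obtain $M'$ by replacing $p$ with a stable set of $\Delta$ vertices, each with the same neighbours and marked edges as $p$. Then $M'$ is good.*

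*Proof.* Let $c$ witness that $M$ is good, and put $m=|M|$. Let $G$ be $H$-free with $n\ge2$ vertices, and suppose that $(G,D)$ has no copy of $M'$. Put $\kappa=\kappa(G,D)$ and $t=\lfloor\kappa^{1/c}\rfloor+1\le\kappa^{1+1/c}$. We must bound $n$ by a fixed power of $\kappa$, so we may assume $n\ge t$.

Every set of $t$ vertices contains a copy of $M$. Hence there are at least $\binom nm/\binom tm\ge(n/t)^m$ copies of $M$, and some copy of $M-p$ has at least $n/t^m$ extensions to $M$. The set of extending vertices has no stable set of size $\Delta$ in $G$, and no clique of size $\kappa+1$. By the Erdős–Szekeres bound, it has at most $(\kappa+1)^\Delta\le\kappa^{2\Delta}$ vertices. Thus $n\le t^m\kappa^{2\Delta}$. ∎

### 4.2 Systems and their quotients

Let $N\ge h$ be an integer, and let $(G,D)$ be a marked graph with $G$ being $H$-free. Consider a number $\theta>0$, a graph $\Pi$, disjoint sets $B_i\subseteq V(G)$ indexed by $V(\Pi)$, and *cores* $C_i\subseteq B_i$.

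For $i\ne j$, call a pair $x\in B_i$, $z\in B_j$ *wrong* if exactly one of $xz\in E(G)$ and $ij\in E(\Pi)$ holds. For a rooted graph $K$, call $x\in B_i$ *$K$-rich* if, for every $W\subseteq B_i\setminus\{x\}$ with $|W|\le N\theta|B_i|$, there is a copy of $K$ in $B_i\setminus W$ with root $x$.

These data form an *$N$-system* if the following hold for every $i$.

- **(S1)** For each $j\ne i$, every $x\in C_i$ forms a wrong pair with at most $\theta|B_j|$ vertices of $B_j$.
- **(S2)** $|C_i|>N\theta|B_i|$, and $D[C_i]$ is connected.
- **(S3)** Every vertex of $C_i$ is both $H^-$-rich and $J$-rich.

Every $N$-system has two further properties.

**(A)** *A vertex $u\notin B_i$ with a neighbour in $C_i$ has more than $N\theta|B_i|$ neighbours in $B_i$. Consequently, $C_i$ and $C_j$ are anticomplete whenever $i,j$ are distinct and nonadjacent in $\Pi$.*

Indeed, suppose that $u$ has a neighbour $x\in C_i$ and at most $N\theta|B_i|$ neighbours in $B_i$. By (S3), some copy of $H^-$ in $B_i$ has root $x$ and avoids all other neighbours of $u$. Adding $u$ gives a copy of $H$, a contradiction. The second assertion now follows from (S1).

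**(B)** *Given at most $N$ vertices in cores other than $C_j$, some vertex of $C_j$ forms no wrong pair with any of them. Consequently, $\Pi$ is $H$-free.*

The first assertion follows from (S1) and (S2). It lets us turn a copy of $H$ in $\Pi$ into a copy in $G$, one vertex at a time.

A *quotient* of the system is a marked graph $(\Pi,D')$ obtained as follows. Choose a representative $b_i\in C_i$ for each $i$, and mark an edge $ij$ of $\Pi$ exactly when $b_ib_j\notin E(G)$.

**Lemma 4.3.** *Let $M$ be good and let $N\ge h$. Let $\mathcal C$ be a class of marked graphs, closed under taking induced subgraphs, whose underlying graphs are $H$-free. Suppose that no quotient of an $N$-system in a member of $\mathcal C$ contains a copy of $M$. Then there is $c>0$ such that $\kappa(G,D)\ge|G|^c$ for all $(G,D)\in\mathcal C$.*

*Proof.* We first prove a local statement.

**Claim.** *There are $d\ge1$ and $y_0\in(0,\frac1{64}]$ such that, for $0<y\le y_0$, every $n$-vertex $(G,D)\in\mathcal C$ has one of the following:*

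- *(i) a $y^2$-restricted set of size at least $y^dn$;*
- *(ii) a blockade of length at least $1/y$ and width at least $y^dn$, with no marked edge between different blocks;*
- *(iii) a set $X$ with $y^dn\le|X|\le yn$ on which at most $2yn$ vertices are mixed.*

*Proof of the claim.* Let $c_1\le1$ witness that $M$ is good, and let $c_2\le1$ witness the EH property of $H^-$. Let $a$ satisfy Theorem 2.3 for both $H^-$ and $J$. Let $d_0\ge 1$ witness the blockade property of $H$. Put
$$q=1+\frac6{c_1c_2},\qquad k=\lceil y^{-q}\rceil,\qquad\theta=y^{2ah+1},\qquad\varepsilon=\frac{\theta}{4k},$$
and $d=d_0(2ah+q+2)+2a+3$. Throughout, $y$ is sufficiently small in terms of $h$ and $N$. In particular, $\varepsilon\ge y^{2ah+q+2}$.

Suppose that (i), (ii) and (iii) all fail. A singleton is restricted, so $n>y^{-d}\ge\varepsilon^{-d_0}$. Hence $G$ has an $\varepsilon$-blockade of width at least $y^{d-2a-3}n$. Keep its $k$ smallest blocks $B_1,\dots,B_k$. The original length is at least $1/\varepsilon\ge k/y$, so these blocks contain at most $yn$ vertices in total. Let $\Pi$ be the graph on $\{1,\dots,k\}$ whose edges are the pairs of density at least $1-\varepsilon$.

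*Constructing the cores.* By Markov's inequality, at most $k(\varepsilon/\theta)|B_i|=|B_i|/4$ vertices of $B_i$ violate the bound in (S1).

Let $K\in\{H^-,J\}$, and let $Y$ be the set of vertices of $B_i$ that are not $K$-rich. For each $x\in Y$, there is a set of at most $N\theta|B_i|$ other vertices that meets every copy of $K$ in $B_i$ rooted at $x$. So the number of copies of $K$ in $Y$ is at most
$$hN\theta|B_i|^{|K|}<\bigl(y^{2a}|B_i|/4\bigr)^{|K|}.$$
If $|Y|\ge|B_i|/4$, then Theorem 2.3, applied to $G[Y]$ with parameter $y^2$, gives (i). Thus $|Y|<|B_i|/4$.

It follows that some $B_i'\subseteq B_i$ with $|B_i'|\ge|B_i|/4$ consists of vertices satisfying the requirements of (S1) and (S3). Suppose that every component of $D[B_i']$ has fewer than $y^3|B_i|$ vertices. Group the components greedily into sets of size between $y^3|B_i|$ and $2y^3|B_i|$, leaving fewer than $y^3|B_i|$ vertices over. This produces at least $(\frac14-y^3)/(2y^3)\ge1/y$ sets, giving (ii).

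So $D[B_i']$ has a component with vertex set $C_i$, where
$$|C_i|\ge y^3|B_i|>N\theta|B_i|.$$
These cores form an $N$-system.

*A vertex mixed on many cores.* Suppose that every vertex outside $\bigcup_iB_i$ is mixed on fewer than $yk$ cores. By averaging, at most $yn$ of these vertices are mixed on some particular core. Since $|\bigcup_iB_i|\le yn$, that core satisfies (iii).

Hence some $u\notin\bigcup_iB_i$ is mixed on $C_i$ for all $i$ in a set $I$ with $|I|\ge yk\ge y^{1-q}$. For each $i\in I$, choose a non-neighbour $b_i\in C_i$ of $u$. Choose the other representatives arbitrarily, and let $(\Pi,D')$ be the resulting quotient.

This quotient has no copy of $M$, and $\Pi$ is $H$-free by (B). Since $M$ is good, there is $I'\subseteq I$ with $|I'|\ge|I|^{c_1/2}$ that is a clique of $\Pi$ or a stable set of $D'$.

In the second case, $\Pi[I']$ is $H^-$-free. To see this, suppose it has a copy of $H^-$ with root $i$. For each other index $j$ of the copy, take $b_j$. No two of these vertices form a wrong pair, by (A) and the stability of $I'$ in $D'$. By (A), $u$ has more than $N\theta|B_i|$ neighbours in $B_i$. By (S1), one of these neighbours, say $z$, forms no wrong pair with any chosen $b_j$. Then $u$, $z$ and the chosen vertices $b_j$ induce $H$, a contradiction.

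In either case, $\Pi$ has a clique or stable set $R$ with
$$|R|\ge|I|^{c_1c_2/2}\ge y^{-3}.$$
Let $m=\min_i|B_i|$. Choose independent uniform $m$-subsets of the blocks $B_i$ with $i\in R$, and let $S$ be their union. Count the edges in $S$ if $R$ is stable, and the non-edges if $R$ is a clique. The expected count is at most
$$\tfrac12\bigl(|R|^{-1}+\varepsilon\bigr)|S|^2\le y^3|S|^2\le y^2|S|^2/8.$$
Lemma 2.4(2) now gives (i). This contradiction proves the claim.

*Iterating the claim.* By Theorem 2.2, there is $b\ge d+1$ such that every $H$-free graph $G$ has a $y_0$-restricted set of size at least $y_0^b|G|$. Choose $0<c\le1/(8b)$ with $2^{1/c}\ge y_0^{-4b}$.

Suppose that $(G,D)\in\mathcal C$ satisfies $\kappa(G,D)<n^c$, where $n=|G|$ is as small as possible. Then $n\ge2$, so $\kappa(G,D)\ge2$ and $n>y_0^{-4b}$. We first note the following.

$(*)$ *For $y\le y_0$, there is no blockade of length at least $y^{-1/2}$ and width at least $y^{2b}n$ whose blocks are pairwise complete in $G$, or pairwise anticomplete in $D$.*

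Indeed, over the blocks $X_j$ of such a blockade, either the clique numbers in $G$ add or the stability numbers in $D$ add. Minimality of $n$ would then give
$$\kappa(G,D)\ge\sum_j\kappa(G[X_j],D[X_j])\ge y^{-1/2}(y^{2b}n)^c\ge n^c.$$

Now let $y\le y_0$, and let $F$ be a $y$-restricted set with $|F|\ge y^bn$. We show that $F$ has a $y^2$-restricted subset of size at least $y^{2b}n$. Suppose not.

Apply the claim to any $U\subseteq F$ with $|U|\ge|F|/2$. Since $y^d|U|\ge y^{2b}n$, outcome (i) is excluded by assumption and outcome (ii) by $(*)$. So there is $X\subseteq U$ with $y^{2b}n\le|X|\le y|F|$ on which at most $2y|F|$ vertices of $U$ are mixed.

If $G[F]$ has maximum degree at most $y|F|$, then at most $y|F|$ vertices of $F$ are complete to $X$. Deleting at most $4y|F|$ vertices from $U$, including $X$, therefore leaves a set anticomplete to $X$. If instead the complement of $G[F]$ has this degree bound, the same argument leaves a set complete to $X$.

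Start with $U=F$ and repeat this step while $|U|\ge|F|/2$. We obtain at least $1/(8y)\ge y^{-1/2}$ sets $X$, pairwise anticomplete or pairwise complete in $G$. This contradicts $(*)$.

By induction, for every $y_i=y_0^{2^i}$ there is a $y_i$-restricted set of size at least $y_i^bn$. Take the least $i$ with $y_i\le n^{-1/(4b)}$, and write $y=y_i$. Since $n>y_0^{-4b}$, we have $i\ge1$, and so $y>n^{-1/(2b)}$. The corresponding set $F$ satisfies $|F|\ge\sqrt n\ge1/y$. Greedy selection gives a clique or stable set of $G$ of size at least
$$\frac{|F|}{y|F|+1}\ge\frac1{2y}\ge y^{-1/2}\ge n^{1/(8b)}\ge n^c.$$
This contradicts $\kappa(G,D)<n^c$. ∎

### 4.3 Marked trees

For $s\ge0$, let $T_s$ be the complete rooted $h$-ary tree of depth $s$, with exactly the edges between depths $s-1$ and $s$ marked. Obtain $T_s^+$ by removing all marks from $T_s$ and attaching one marked pendant edge to each vertex of depth $s$.

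**Lemma 4.4.** *For every $s\ge1$, the marked tree $T_s$ is good.*

*Proof.* The marked graph $T_0^+$ is a single marked edge, so it is good. If $T_s^+$ is good, then so is $T_{s+1}$: apply Lemma 4.2 to each added pendant vertex in turn. It remains to show that if $s\ge1$ and $T_s$ is good, then $T_s^+$ is good.

Let $N=h+|T_s^+|$. We show that if a quotient of an $N$-system in $(G,D)$ contains $T_s$, then $(G,D)$ contains $T_s^+$. Identify the vertices of the copy of $T_s$ with indices of the system, and choose vertices of $G$ as follows.

- For each $i$ of depth $s-1$, take the representative $b_i$.
- Let $j$ have depth $s$ and parent $i$. The edge $ij$ is marked, so $b_i$ has the non-neighbour $b_j$ in $C_j$. By (B), it also has a neighbour in $C_j$. Since $D[C_j]$ is connected, it has an edge $x_jx_j'$ such that $b_i$ is adjacent to $x_j$ and not to $x_j'$. Take both $x_j$ and $x_j'$.
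- For each index of depth at most $s-2$ in turn, use (B) to take a vertex of its core that forms no wrong pair with any vertex already chosen.

All the required edges are present, and each edge $x_jx_j'$ is marked. By (A), there are no edges between cores whose indices are nonadjacent in $T_s$. So the chosen vertices form a copy of $T_s^+$.

Now apply Lemma 4.3 with $M=T_s$ to the class of marked graphs that have $H$-free underlying graph and no copy of $T_s^+$. It shows that $T_s^+$ is good. ∎

*Proof of Proposition 4.1.* In case (1), $H$ is an induced subgraph of the underlying tree of $T_h$. So if $G$ is $H$-free, then $(G,G)$ has no copy of $T_h$. Lemma 4.4 gives $\omega(G)\alpha(G)\ge|G|^c$ for a fixed $c>0$, as required.

In case (2), let $\rho$ be the root of $J\bar{\mathsf L}$, and let $R=H-V(J)$. The graph $R$ consists of a path starting at $\rho$, with leaves attached. Let $M$ be obtained from $R$ by adding a new leaf $p$ at $\rho$ and marking only the edge $\rho p$.

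The marked tree $T_h$ contains a copy of $M$. To find one, put $p$ at depth $h$ and $\rho$ at its parent, run the path upwards from $\rho$, and use other children for the attached leaves. Hence $M$ is good.

Suppose that $G$ is $H$-free and that a quotient of an $h$-system in $(G,D)$ contains $M$. Identify the vertices of this copy with indices. Take $b_\rho$, and use (B) to extend it to a copy of $R$ with one vertex in each corresponding core. The vertex $b_p$ is nonadjacent to $b_\rho$ because $\rho p$ is marked. By (A), it is nonadjacent to the other chosen vertices as well.

Let $W$ be the set of vertices of $B_p\setminus\{b_p\}$ that form a wrong pair with a vertex of this copy of $R$. By (S1), $|W|\le h\theta|B_p|$. By (S3), there is a copy of $J$ in $B_p\setminus W$ with root $b_p$. Its non-root vertices are adjacent to $b_\rho$ and to no other vertex of the copy of $R$. The two copies together induce $H$, a contradiction.

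So Lemma 4.3 applies, with $N=h$, to the class of all marked graphs with $H$-free underlying graph. Taking $D=G$ gives $\omega(G)\alpha(G)\ge|G|^c$ for every $H$-free graph $G$. ∎

## 5. Proofs of the theorems

*Proof of Theorem 1.2.* We use induction on the length of $w$. The result is trivial for length at most one. Every prefix of an admissible word is admissible, so every proper prefix of $w$ gives a graph with the EH property.

Interchanging barred and unbarred letters complements the graph, so we may assume that the last run is unbarred. Changing a final $\mathsf P$ to $\mathsf L$ changes only the root, so we may assume that $w$ ends in $\mathsf L$. Let $H=\Gamma(w)$, and let $v$ be its last vertex. Then $v$ is a leaf, and $H-v$ has the EH property.

If $w$ ends in $\mathsf{PL}$, then the last two vertices are leaves with the same neighbour. In that case $H$ is obtained from $H-v$ by substituting a two-vertex stable set for a vertex, and Theorem 2.1 applies.

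Otherwise the last run is a single $\mathsf L$ or ends in $\mathsf{LL}$. So all runs are closed, and $H$ has the blockade property by Proposition 3.1. If $w$ has only one run, then $H$ is a tree. If it has more, then the penultimate run is barred and closed, so it ends in $\bar{\mathsf L}$. In that case $H=J\bar{\mathsf L}w'$, where $J$ comes from a proper prefix and $w'$ is a word in $\mathsf L,\mathsf P$. In both cases, Proposition 4.1 shows that $H$ has the EH property. ∎

*Proof of Theorem 1.3.* The EH property implies the blockade property, by Theorem 2.3 and Lemma 2.4(1).

Conversely, let $H$ be a forest with the blockade property, and use induction on $|H|$. If $H$ has no edges, it has the EH property by the Erdős–Szekeres bound. Otherwise let $v$ be a leaf. Every $(H-v)$-free graph is $H$-free, so $H-v$ has the blockade property, and hence the EH property by induction. Proposition 4.1(1) completes the proof. ∎
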